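\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\gv}{\operatorname{gv}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Flexibility of the Godbillon--Vey invariant for taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth co-oriented foliation of a closed oriented $3$--manifold
with no sphere or torus leaves is a $C^0$ limit of smooth taut foliations with
any prescribed Godbillon--Vey invariant, and even in any prescribed cobordism
class, unless it is an algebraic Anosov foliation or a foliation without
holonomy of a torus bundle. This is a converse to the rigidity theorem of Ghys.
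It follows that on every closed oriented hyperbolic $3$--manifold, rational
homology spheres included, the set of Godbillon--Vey invariants of smooth
co-oriented taut foliations is either empty or all of $\R$. In particular there
is no bound in terms of volume, which answers a question of Calegari.
\end{abstract}

\maketitle

\section{Foliations with prescribed Godbillon--Vey invariant}

\subsection{Flexible foliations}

\begin{defn}
Let $\F$ be a co-oriented $C^\infty$ codimension one foliation of a closed,
connected, oriented $3$--manifold $M$. We call $\F$ \emph{flexible} if for every
foliated cobordism class $x$, it is a limit of such foliations of $M$ belonging
to the class $x$. Limits are taken in the $C^0$ topology on tangent plane fields.
\end{defn}

These conventions on $\F$ and $M$ hold throughout. Note that a limit of flexible
foliations is flexible.

If $\F$ is defined by a $1$--form $\omega$ with $d\omega=\eta\wedge\omega$, its
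\emph{Godbillon--Vey invariant} is $\gv(\F)=\int_M\eta\wedge d\eta$. This number
depends only on the cobordism class, and Thurston \cite{Th72} showed that it
takes every real value. So a flexible foliation can be approximated by
foliations with any given invariant.

A foliation with no torus leaves is taut (see \cite{CC}), and a foliation is taut
exactly when it is transverse to some volume-preserving flow \cite{Su}. Tautness
is therefore an open condition. Close approximations to a taut foliation are
taut, and have homotopic plane fields.

Thurston realized all real numbers on $S^3$, where Reeb components are
unavoidable. He also made $\gv$ vary among foliated circle bundles over surfaces,
which are taut. On the other hand, there are strong rigidity theorems. Brooks and
Goldman \cite{BG} proved that the transversely projective foliations of a fixed
manifold have only finitely many invariants. Ghys \cite{Gh93} proved that a smooth
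foliation transverse to the fibers of the unit tangent bundle of a closed
hyperbolic surface is diffeomorphic to the weak stable foliation of the geodesic
flow of some hyperbolic metric. All these foliations have the same invariant, so
none of them is flexible. Calegari asks in \cite{Ca03} whether the
Godbillon--Vey invariants of the taut foliations of a hyperbolic $3$--manifold
can be bounded in terms of its volume.

An \emph{algebraic Anosov foliation} is one diffeomorphic to the weak stable
foliation of the suspension of a linear Anosov map of the torus, or of the
diagonal flow on a compact quotient of $\widetilde{SL}(2,\R)$. Our goal,
Theorem~\ref{main}, is that away from torus bundles a foliation with no sphere
or torus leaves is either flexible or algebraic Anosov. This is elementary when
there is a compact leaf. The work lies in the remaining case, which is the only
one that occurs for taut foliations of rational homology spheres, and in which
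every leaf may be a plane or an annulus.

\subsection{Blocks}

Fix a smooth vector field positively transverse to $\F$, and call its orbits
\emph{vertical}.

\begin{defn}
A \emph{block of genus $g$} is an embedded product $P\times[-\epsilon,\epsilon]$,
where $P$ is a compact connected surface of genus $g$, each $P\times\{y\}$ lies
in a leaf, and the intervals are vertical.
\end{defn}

By Reeb stability, a compact connected subsurface of a leaf along which the
holonomy is trivial is the middle level of a block.

Let $\D$ be the group of compactly supported smooth diffeomorphisms of $(-1,1)$.
Let $\Sigma$ be a closed connected oriented surface. Since $\D$ is convex, a
homomorphism $\rho\colon\pi_1(\Sigma)\to\D$ suspends to a foliation of
$\Sigma\times[-1,1]$ which is transverse to the intervals and is a product near
the top and bottom. Gluing top to bottom gives a foliation of
$\Sigma\times S^1$, whose cobordism class we denote $[\rho]$. We use two
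theorems about $\D$.
\begin{itemize}
\item The foliated cobordism group is $H_3(B\Gamma_1^+;\Z)$, and suspension
gives an isomorphism to it from the homology $H_2(\D;\Z)$ of the discrete group
$\D$ (Mather \cite{Ma} and Thurston \cite{Th76}; see also \cite{Gh89}). In
particular every cobordism class is of the form $[\rho]$.
\item Every element of $\D$ is a product of two commutators \cite{BIP,Ts08}.
\end{itemize}

\begin{lem}\label{block}
A foliation which contains a block of genus at least $2$ is flexible.
\end{lem}
\begin{proof}
Suppose first that $\rho$ is as above and that $\F$ has a block
$P\times[-\epsilon,\epsilon]$ of genus at least that of $\Sigma$. We may assume
that the suspension of $\rho$ is a product over a neighborhood of a disk
$D\subset\Sigma$. Embed $\Sigma-\inte D$ in $P$, preserving orientation, and
replace the product foliation of $(\Sigma-\inte D)\times[-\delta,\delta]$ by the
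suspension, scaled vertically by $\delta$. The result is smooth, and tends to
$\F$ as $\delta\to0$.

Near the boundary of the modified region, both foliations are defined by the
real valued function $y$. Their classifying maps can thus be taken constant
there, and the change in $H_3(B\Gamma_1^+;\Z)$ depends only on the inserted
piece. Making the same insertion in the product foliation of $\Sigma\times S^1$,
which is null-cobordant, shows that the change is $[\rho]$.

Now let $\F$ have a block of genus at least $2$. Insert a nontrivial $\rho$, with
$\Sigma$ of genus $2$, that factors through $\Z$. This does not change the
cobordism class, since $H_2(\Z;\Z)=0$. Some leaf of the new foliation contains an
infinite cyclic cover of $\Sigma-\inte D$, along which the holonomy is trivial.
This cover has infinite genus, so the new foliation has blocks of every genus. A
second insertion then changes the class by any amount we please.
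\end{proof}

A block can also be used to absorb holonomy, by the familiar device of writing
that holonomy as a product of commutators.

\begin{lem}\label{fill}
Let $Q$ be a compact connected oriented surface of genus at least $2$ with
nonempty boundary. Suppose a foliation is given near $\partial Q\times[-1,1]$,
which is transverse to the intervals and is a product near the top and bottom.
Then it extends to a foliation of $Q\times[-1,1]$ with the same two properties.
\end{lem}
\begin{proof}
The holonomies around the boundary circles lie in $\D$, and their product is a
product of two commutators. So there is a homomorphism $\pi_1(Q)\to\D$ with these
boundary values. Its suspension is isomorphic to the given foliation over a
collar of $\partial Q$. This trivializes the bundle over the collar, and the
trivialization extends over $Q$ because $\D$ is convex.
\end{proof}

\subsection{Compact leaves}

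The next lemma is an instance of the flattening trick of Muller and Tsuboi; see
\cite{Ts84}.

\begin{lem}\label{compact}
A foliation with a compact leaf of genus at least $2$ is flexible.
\end{lem}
\begin{proof}
In a tubular neighborhood $\Sigma\times(-1,1)$ of the leaf, $\F$ is the kernel of
$dz-z\,b_z$, where $b_z$ is a smooth family of $1$--forms on $\Sigma$. Choose a
smooth odd function $\psi$ which vanishes on $[0,\frac14]$, has positive
derivative on $(\frac14,\infty)$, equals $y$ for $y\ge\frac12$, and satisfies
$\psi(\frac14+u)=\exp(-\exp(1/u))$ for small $u>0$. At these last points
$\psi/\psi'=u^2e^{-1/u}$, so $\psi/\psi'$ extends by zero to a smooth function
$q$. Substituting $z=\delta\psi(y/\delta)$ leads to the smooth integrable form
$$dy-\delta\,q(y/\delta)\,b_{\delta\psi(y/\delta)}.$$
It defines $\F$ for $|y|\ge\delta/2$, and a product for $|y|\le\delta/4$. These
foliations are flexible by Lemma~\ref{block}, and tend to $\F$ as $\delta\to0$.
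\end{proof}

\section{Shearing along bands}

In this section $\F$ has no compact leaves, and $K$ is a minimal set in which
some leafwise loop has nontrivial linear holonomy. We will make a block by
cutting $\F$ along vertical bands and regluing with a shear. Shearing along a
closed vertical annulus is a standard operation (see for instance
\cite[\S3.2]{Ca99}), but our bands have free ends, where the result is singular.
We use contracting holonomy to shrink these ends until they fit into the block
that the shear has created, and then remove them with Lemma~\ref{fill}. The idea
of gathering singularities in a place where commutators can fill them goes back
to Thurston's existence theorems, such as \cite{Th76}.

\subsection{Contracting loops}

We will use the following observation several times. If $U$ is an unbounded
component of the complement of a compact subsurface in a leaf of $K$, then $U$
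contains arbitrarily large balls. Its closure in $M$ therefore contains a leaf,
and so equals $K$.

A \emph{contracting loop} is an oriented simple closed curve in a leaf of $K$
whose holonomy has derivative less than $1$.

\begin{lem}\label{loops}
There are a compact transversal $J$ and an infinite sequence of loops $\gamma_i$
in leaves of $K$ with the following properties.
\begin{enumerate}
\item Each $\gamma_i$ is a concatenation of paths of uniformly bounded length
which start and end on $J$, and whose holonomies have derivative at most
$\frac12$.
\item A compact subset of a leaf meets only finitely many $\gamma_i$.
\item Every neighborhood of $\gamma_i$ in its leaf contains a contracting loop.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h\colon J\to J$ be a holonomy map which contracts $J$ to an interior point
$x_0\in K$, with $h'<1$. The leaf of $x_0$ returns to the interior of $J$ at some
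$x_1\ne x_0$. Let $k$ be a holonomy germ taking $x_0$ to $x_1$. For $m$ large,
$f_0=h^m$ and $f_1=kh^m$ map $J$ to disjoint subintervals, with derivative at
most $\frac12$. The expanding map formed by $f_0^{-1}$ and $f_1^{-1}$ has
infinitely many periodic orbits. These are disjoint and lie in $K$, and each
gives a loop satisfying (1).

A bounded subset of a leaf contains only finitely many points of $J$, which gives
(2). For (3), the logarithm of the linear holonomy is a nonzero homomorphism on
the first homology of a connected neighborhood of $\gamma_i$, and this group is
generated by simple closed curves.
\end{proof}

Let $c$ be a contracting loop, and $L_c$ its leaf. By Sternberg's linearization
theorem, $c$ has arbitrarily thin neighborhoods
$$N=\{(\theta,r,z):\theta\in\R/\Z,\ |r|\le1,\ |z|\le1\}$$
in which $c=\{r=z=0\}$, the $z$--lines are vertical, and the leaves are locally
the level sets of $ze^{\kappa\theta}$, for some $\kappa>0$. We take these
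coordinates to extend a little beyond $N$. We are free to change the sign of $r$.
Write $N_\pm$ for the faces $\{r=\pm1\}$, and $A$ for the annulus $N\cap\{z=0\}$.

Every other leaf of $\F|_N$ is a \emph{half-strip}, which enters through
$|z|=1$ and spirals towards $A$. Its boundary is connected and includes an edge
on $N_+$. The vector field
$$V=\partial_\theta-\kappa r\,\partial_r-\kappa z\,\partial_z$$
is tangent to $\F$, and its forward orbits stay in $N$ and converge to $c$.

\subsection{Bands and diagrams}

\begin{defn}
A \emph{band} is an embedding $\beta\colon\R\times[-1,1]\times I\to M$, with
coordinates $(t,w,s)$, where $I$ is a compact interval with $0$ in its interior,
such that:
\begin{enumerate}
\item the level sets of $s$ lie in leaves, the $s$--lines are vertical, and the
level $s=0$ lies in $K$;
\item $\beta^{-1}(N)$ consists of the two \emph{tails} $\{|t|\ge1\}$, in which
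the $t$--lines are orbits of $V$, and the two \emph{end faces} $\{t=\pm1\}$ lie
in the interior of $N_+$;
\item the levels $s\in\partial I$ do not lie in $L_c$.
\end{enumerate}
A \emph{system of bands} is a finite set of disjoint bands, such that the
$\theta$--coordinates of all end faces lie in the interior of one proper subarc
of $\R/\Z$. To \emph{thin} a band is to replace $I$ by a smaller interval.
\end{defn}

A band is properly embedded in $M-c$. Suppose we are given finitely many disjoint
simple arcs in leaves of $K$, with endpoints in the interior of $N_+$ and
otherwise disjoint from $N$. We can make them tangent to $V$ at their ends,
thicken them slightly, and add the forward orbits of the end faces. This produces
a system of bands. Condition (3) is easily arranged, since a leaf meets a
transversal in a countable set.

\begin{defn}
A \emph{tree} is a finite tree embedded in a leaf other than $L_c$, which meets
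the bands only at some of its endpoints, called its \emph{feet}. Each foot must
have the form $\beta(0,\pm1,s)$ with $s\in\inte I$. It is \emph{positive} or
\emph{negative} according to the sign, and $s$ is its \emph{level}.

A \emph{diagram} is a finite set of disjoint trees, together with a bijection
between the negative and positive feet on each band which preserves the order of
the levels. Its \emph{graph} has a vertex for each tree and an edge for each
matched pair of feet.
\end{defn}

A tree can be pushed vertically into nearby leaves. Apart from countably many
which lie in $L_c$, the small push-offs are again trees. Trees in different
leaves are of course disjoint. Since we may discard trees and cut off feet, every
subgraph of the graph of a diagram is the graph of a diagram.

\begin{lem}\label{amplify}
Suppose a system of bands has a diagram whose graph is connected and has first
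Betti number $b_1\ge2$. Then it has a diagram whose graph is connected, has no
separating edge, and contains five disjoint non-planar subgraphs.
\end{lem}
\begin{proof}
Let $G$ be the graph of a diagram, with trees $T_v$. We claim that every finite
subgraph of a $\Z^d$--cover of $G$ is the graph of a diagram. Orient each edge
$e$ from its negative foot to its positive foot. The cover has vertices $(v,m)$
with $m\in\Z^d$, and there are $n_e\in\Z^d$ such that an edge $e$ from $v$ to
$v'$ lifts to edges from $(v,m)$ to $(v',m+n_e)$.

Order $\Z^d$ lexicographically. For the finitely many vertices $(v,m)$ we need,
take push-offs of $T_v$ whose heights increase with $m$, and match their feet as
the edges dictate. If the push-offs are small, lifts of different edges are
ordered on both sides of a band as they were in $G$. Lifts of the same edge are
ordered in the same way on both sides because translation by $n_e$ preserves the
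order. This proves the claim.

If $G$ is connected and $b_1(G)\ge2$, a connected infinite cyclic cover of $G$ has
infinite first Betti number. By the claim we may therefore assume $b_1(G)=3$. In
the maximal abelian cover of $G$, collapsing the lifts of a spanning tree gives
the cubic lattice in $\R^3$. Take the subgraph corresponding to a large cube in
this lattice, and repeatedly delete vertices of valence one. The result has no
separating edge, because the cube has no separating edge or vertex. The cube
contains five disjoint $3\times3\times3$ grids, and each gives a non-planar
subgraph. Indeed such a grid is bipartite with $27$ vertices and $54$ edges,
whereas a simple planar bipartite graph on $27$ vertices has at most $50$ edges.
\end{proof}

\subsection{Closing up the ends}

\begin{thm}\label{shear}
Suppose $\F$ has a system of bands with the following property: for every
$\delta>0$, the bands can be thinned so that their intervals have length less
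than $\delta$, and so that they have a diagram whose graph is connected with
$b_1\ge2$. Then $\F$ is flexible.
\end{thm}
\begin{proof}
Fix $\delta$, thin the bands, and take a diagram as in Lemma~\ref{amplify}.
Discard any band on which it has no feet. We construct a foliation within
$O(\delta)$ of $\F$ that has a block of genus $2$, where the implied constant
depends only on the original system of bands. By Lemma~\ref{block} this suffices.

\smallskip
\emph{Joining the diagram to $A$.}
Let $c_-=A\cap N_-$, and let $U$ be the component of $L_c-\inte A$ containing
$c_-$. If $U$ were compact, then either $L_c$ would be compact, or $c$ would
bound a compact surface and have trivial linear holonomy. So $U$ is unbounded. It
accumulates on all of $K$, and in particular it meets the bands outside $N$.

Hence there is a simple arc $\sigma$ in $U$ which starts on $c_-$, ends on a side
$\{w=\pm1\}$ of a band, and otherwise misses $A$ and the bands. By condition (3)
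it ends at an interior level. Running alongside the band, we can make it end at
$t=0$. This does not meet $A$, since the side in question meets $A$, if at all,
only in entire tails. We treat $\sigma$ as one more tree, with a single foot. It
is disjoint from the other trees because it lies in $L_c$.

Among the feet of the diagram on the same side of the same band, choose one whose
level is adjacent to that of the foot of $\sigma$. Cut it off, and match its
partner with the foot of $\sigma$ instead. The matching still preserves order.
The new graph is connected, since the old one had no separating edge, and it
still contains four disjoint non-planar subgraphs.

\smallskip
\emph{The shear.}
Thicken each tree $T$ vertically to a product $T\times[-\epsilon,\epsilon]$
foliated by push-offs. For small $\epsilon$ these products are disjoint, and meet
the bands only over the feet. Each foot gives an increasing embedding
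$[-\epsilon,\epsilon]\to\inte I$. Because the matching preserves order, for each
band there is a compactly supported diffeomorphism $\phi$ of $\inte I$ such that
$\phi\circ\iota_-=\iota_+$ whenever $\iota_-$ and $\iota_+$ are the embeddings
given by a matched negative and positive foot.

Fix a smooth function $\chi\colon[-1,1]\to[0,1]$ equal to $0$ near $-1$ and to
$1$ near $1$. In each band, replace $\F$ by the foliation with leaves
$$s=s_0+\chi(w)\,(\phi(s_0)-s_0),\qquad s_0\in I.$$
This gives a smooth foliation $\F_\infty$ of $M-c$, transverse to the vertical
direction. Matched feet are now joined by disjoint leafwise arcs in the squares
$\{t=0\}$. With the trees, these arcs form a connected graph $\Delta$ embedded in
a leaf of $\F_\infty$. By the choice of $\phi$, the holonomy along $\Delta$ is
trivial.

The graph $\Delta$ meets $A$ only at the initial point of $\sigma$. Choose a
proper subarc $\alpha\subset c_-$ whose interior contains this point and the
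$\theta$--coordinates of all the end faces. Let $P$ be a thin regular neighborhood
of $\Delta\cup\alpha$ in the leaf, taken on the outside of $A$, so that
$P\cap A=\alpha\subset\partial P$. It contains four disjoint non-planar graphs,
so its genus is at least $4$.

After decreasing $\epsilon$, thicken $P$ to a block
$B=P\times[-\epsilon,\epsilon]$ of $\F_\infty$. We take the last coordinate to be
$y=ze^{\kappa\theta}$ near $\alpha$, for a fixed branch of $\theta$. By
compactness we may assume that $B$ meets some neighborhood of $A$ in $N$ only in
the face $\alpha\times[-\epsilon,\epsilon]\subset N_-$.

\smallskip
\emph{Diverting the tails.}
The tail with end face $E\subset N_+$ is parameterized by
\begin{equation}\label{tail}
\bigl((\theta,1,z),\,r\bigr)\longmapsto
\bigl(\theta-\kappa^{-1}\log m(r),\ r,\ m(r)z\bigr),\qquad(\theta,1,z)\in E,
\end{equation}
where $m(r)=r$ and $0<r\le1$. In these coordinates $\F_\infty$ is the product of
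a foliation of $E$ with the $r$--interval.

For a large integer $n$, choose a smooth function $m_n$ with $0\le m_n'\le1$,
such that $m_n(r)=r$ for $r\ge2e^{-\kappa n}$ and $m_n(r)=e^{-\kappa n}$ for
$r\le0$. Replace each tail by the one obtained from \eqref{tail} with $m=m_n$ and
$-1\le r\le1$. The new tails are disjoint, and their $r$--lines lie in leaves of
$\F$. Foliate them by the same product as before, and use $\F$ on the rest of
$N$.

This changes $\F_\infty$ only in the part of $N$ where $|z|\le2e^{-\kappa n}$.
Since $n$ is an integer, the new tails end on $N_-$ in the sets
$$E_n=\{(\theta,-1,e^{-\kappa n}z):(\theta,1,z)\in E\}.$$
For $n\ge n_0$, say, these lie in the interior of the face
$\alpha\times[-\epsilon,\epsilon]$, and the modification does not otherwise meet
$B$. We obtain a smooth foliation $\F_n$ of $M-\inte B$. Near $E_n$ it is
independent of $r$, so it continues a little way into $B$. Along the rest of
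$\partial B$ it agrees with the product foliation of $B$.

We check that $\F_\infty$ and $\F_n$ are within $O(\delta)$ of $\F$, uniformly in
$n$. In a band, the new plane field is the kernel of $ds-u\,dw$, where
$|u|\le\delta\max|\chi'|$. Its angle with $T\F$ is therefore
$O(\delta\,|dw|\,|\partial_s|)$. Outside $N$ the last two factors are bounded. In
a tail, $w$ is a fixed function of $\theta+\kappa^{-1}\log m(r)$, so
$|dw|=O(1/m(r))$, while \eqref{tail} gives $|\partial_s|=O(m(r))$. This proves
the estimate.

\smallskip
\emph{Filling in the block.}
Choose a subsurface $P_0\subset\inte P$ of genus $2$ with connected boundary.
Then $Q=P-\inte P_0$ is connected and has genus at least $2$. Keep the product
foliation on $P_0\times[-\epsilon,\epsilon]$, and use Lemma~\ref{fill} to extend
$\F_{n_0}$ over $Q\times[-\epsilon,\epsilon]$.

For $n>n_0$, the boundary data of $\F_n$ are obtained from those of $\F_{n_0}$ by
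the scaling $y\mapsto e^{-\kappa(n-n_0)}y$. So we can extend $\F_n$ by scaling
this one filling, and using the product above and below it. As $n\to\infty$, the
scaled fillings converge in $C^0$ to the product foliation $\F_\infty|_B$. For
large $n$ we therefore have a smooth foliation of $M$, within $O(\delta)$ of
$\F$, which contains the block $P_0\times[-\epsilon,\epsilon]$.
\end{proof}

\section{General taut foliations}

It remains to find bands and diagrams. In the next two subsections we keep the
assumptions on $\F$ and $K$ from the previous section.

\subsection{Leaves with non-cyclic fundamental group}

\begin{lem}\label{noncyclic}
If some leaf $L$ of $K$ has non-cyclic fundamental group, then $\F$ is flexible.
\end{lem}
\begin{proof}
The surface $L$ is orientable and non-compact. It contains a wedge of two circles
$W$, with a regular neighborhood $R$, such that each component of $L-\inte R$ is
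unbounded and has connected boundary. If $L$ has positive genus, take two curves
which cross once. Otherwise $L$ is planar with at least three ends, and we let
$R$ be a pair of pants separating three of them. By Lemma~\ref{loops} we may
choose $c$ and $N$ disjoint from $R$.

Each component $U$ of $L-\inte R$ accumulates on $c$. So it contains an arc from
$\partial U$ to $\partial N$ which otherwise misses $N$. For at most one $U$ this
arc ends on $A$, and we choose the sign of $r$ so that it then ends on $N_+$.
Any other such arc ends on a half-strip, and by following the boundary of the
half-strip we can make it end in the interior of $N_+$ too. We may take all these
arcs to be simple.

Let $a_1,a_2$ be disjoint properly embedded arcs in $R$, where $a_i$ crosses the
$i$th circle of $W$ once and misses the other circle. Use parallel copies of the
arcs just found, spread out in a collar of $\partial R$, to extend $a_1$ and
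$a_2$ to disjoint simple arcs ending on $N_+$. Thicken these to a system of two
bands, so that $W$ crosses each band exactly once, along $t=0$.

The part of $W$ outside the bands, pushed slightly off $L$, is a tree with one
foot on each side of each band. It forms a diagram whose graph has one vertex and
two edges. This remains true however much the bands are thinned, so
Theorem~\ref{shear} applies.
\end{proof}

\subsection{Planes and annuli}

Now suppose that $K=M$, and that every leaf is a plane or an annulus. An
invariant transverse measure would have full support, which is incompatible with
contracting holonomy. So by Candel's theorem \cite{Can} there is a leafwise
metric of curvature $-1$ which is continuous on $M$, together with all its
leafwise derivatives. The injectivity radius of the leaves is bounded below, so
the annuli have no cusps.

Some leaf is a plane. Indeed, there is a leaf $\lambda$ without holonomy
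\cite{EMT}. If $\lambda$ were an annulus, its core would thicken to a vertical
annulus foliated by closed curves, all essential in $M$ by Novikov's theorem.
Being dense, $\lambda$ would contain infinitely many of these curves, and they
would leave every compact subset of $\lambda$. But in a hyperbolic annulus
without cusps, essential loops of bounded length stay in a compact set.

The logarithm of the linear holonomy along a leafwise path is, up to sign, the
integral of $\eta$, which is bounded and is closed on leaves. In the universal
cover of a leaf it is thus at most a constant times the distance between the
endpoints. So paths of bounded speed along which holonomy contracts at a definite
exponential rate are uniform quasigeodesics. This applies to the lifts of the
loops $\gamma_i$ of Lemma~\ref{loops}, and to the forward orbits of $V$ in $N$.

\begin{lem}\label{ideal}
Given a leaf $L$, there is a contracting loop $c$ outside $L$. For any such $c$
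and its neighborhood $N$, each lift of a half-strip to the universal cover
$\tilde L$ converges to a single ideal point, and these points are dense in
$\partial\tilde L$.
\end{lem}
\begin{proof}
If $L$ is a plane it contains no $\gamma_i$. If $L$ is an annulus, any
$\gamma_i$ in $L$ lies within a uniform distance of the closed geodesic, so $L$
contains only finitely many of them. In either case Lemma~\ref{loops} provides
$c$.

A half-strip lies within a bounded distance of its central $V$--orbit, so each
lift has a single ideal point. By minimality, every ball of some fixed radius in
$L$ meets $N$. Given $\xi\in\partial\tilde L$, we can therefore choose points
$x_k\to\xi$ in lifted half-strips. Suppose some neighborhood of $\xi$ contains no
ideal point of a half-strip. Then the forward $V$--orbits of the $x_k$, being
uniform quasigeodesics, all meet one compact subset of $\tilde L$. Such a set
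meets only finitely many lifted half-strips. One of these contains infinitely
many $x_k$ and so converges to $\xi$, a contradiction.
\end{proof}

The geodesic and stable horocycle flows of the leaves generate a continuous
action of the affine group on the unit tangent bundle of $\F$; this action is
studied in \cite{MMV}. An orbit consists of the vectors in a leaf $L$ that point
at a given point of $\partial\tilde L$. Let $Z$ be a minimal nonempty closed
invariant set. It projects onto $M$, and for each leaf $L$ it determines a
nonempty closed $\pi_1(L)$--invariant set $Z_L\subset\partial\tilde L$.

Either every $Z_L$ is a single point, or not. The first alternative is close to
the notion of a spine in \cite{Ca06}. To deal with it we use the following
theorem of Asaoka \cite{As}, which builds on the work of Ghys \cite{Gh93}.
\emph{Suppose a smooth foliation $\F$ of a closed $3$--manifold is tangent to a
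smooth nonsingular vector field $Y$, whose flow contracts the line bundle
$T\F/\langle Y\rangle$ at a uniform exponential rate. Then $Y$ is Anosov, and
$\F$ is an algebraic Anosov foliation.}

\begin{lem}\label{anosov}
If every $Z_L$ is a single point, then $\F$ is an algebraic Anosov foliation.
\end{lem}
\begin{proof}
In this case $Z$ is the graph of a continuous unit vector field $Y_0$ tangent to
$\F$. It is smooth on each leaf, with covariant derivative
$\nabla_vY_0=-v+\langle v,Y_0\rangle Y_0$. So its first leafwise derivatives are
continuous on $M$, and its leafwise divergence is $-1$.

Mollifying in foliation charts and using a partition of unity, we get a smooth
vector field $Y$ tangent to $\F$ which is close to $Y_0$, together with its first
leafwise derivatives. Then $Y$ is nonsingular, with leafwise divergence less than
$-\frac12$. Its flow preserves $Y$ and contracts leafwise area at a uniform
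exponential rate. It therefore contracts $T\F/\langle Y\rangle$ at such a rate,
and Asaoka's theorem applies.
\end{proof}

\begin{lem}\label{two}
If some $Z_L$ has more than one point, then $\F$ is flexible.
\end{lem}
\begin{proof}
Choose distinct $\xi_+,\xi_-\in Z_L$. If $L$ is an annulus, we take them to be the
fixed points of $\pi_1(L)$. These do lie in $Z_L$, since the orbit of any other
point accumulates on both. In either case, the two arcs of
$\partial\tilde L-\{\xi_+,\xi_-\}$ are invariant under $\pi_1(L)$.

By Lemma~\ref{ideal}, choose $c$ outside $L$, and choose two half-strips in $L$
whose lifts converge to points of these two different arcs. The half-strips in
$L$ form a locally finite family and have connected boundaries, so $L-N$ is
connected. Join the $N_+$--edges of the two chosen half-strips by a simple arc
through $L-N$, and thicken it to a band $\beta$.

The line $\beta(\R,0,0)$ lifts to a properly embedded line in $\tilde L$ whose
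ideal endpoints separate $\xi_+$ from $\xi_-$. Choose notation so that $\xi_+$ is
on the positive side, where $w>0$. Lift $x_0=\beta(0,0,0)$ to this line, and let
$v_\pm\in Z$ be the vectors at $x_0$ pointing at $\xi_\pm$.

For $x$ near $x_0$, consider the $t$--line through $x$, lifted to the universal
cover of its leaf. Its two ends are uniform quasigeodesics, and compact segments
of it depend continuously on $x$. So its two ideal endpoints, viewed as unit
vectors at $x$, depend continuously on $x$. Hence there are neighborhoods $O_\pm$
of $v_\pm$ and an angle $\vartheta>0$ such that each $v\in O_\pm$
\begin{itemize}
\item points at an ideal point on the $\pm$ side of the $t$--line through its
basepoint;
\item makes an angle at least $\vartheta$ with the directions of both endpoints
of that line.
\end{itemize}

Fix a leaf $\lambda$ which is a plane; it is not $L_c$. Thin the band as much as
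desired, keeping the levels $\partial I$ out of $\lambda$, and shrink $O_\pm$ so
that their basepoints lie in the thinned band. The band meets $\lambda$ in a
locally finite family of disjoint, properly embedded strips, one for each level
lying in $\lambda$. Each strip separates $\lambda$ into a positive and a negative
side.

Identify $\lambda$ with the upper half-plane so that $\infty\in Z_\lambda$. Since
$Z$ is compact and minimal, finitely many translates of $O_+$ cover $Z$. So there
is $d$ such that every ball of radius $d$ in $\lambda$ contains a point at which
the upward unit vector lies in $O_+$. If this point is $a+ib$, the strip through
it has its endpoints within $b\cot(\vartheta/2)$ of $a$, and has $\infty$ on its
positive side.

Apply this to three balls centered at height $1$ and very far apart. We get three
strips whose endpoints bound disjoint intervals of the real line. Each of these
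strips lies on the positive side of the other two. In the same way, $O_-$ gives
three strips each lying on the negative side of the other two.

Call the components of the complement of all the strips in $\lambda$
\emph{regions}. The regions and strips are the vertices and edges of a simplicial
tree. None of our first three strips separates the other two, so some region is
adjacent to at least three strips. Next, follow the path in this tree from one of
the three strips to another. It leaves the first strip by its positive side and
reaches the last by its positive side. Just before it first reaches a strip by
the positive side, it crosses a region adjacent to the positive sides of two
strips. Similarly, some region is adjacent to the negative sides of two strips.

In these regions we can draw a tree $T_0$ with three feet, a tree $T_+$ with two
positive feet, and a tree $T_-$ with two negative feet. Take two push-offs of
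$T_0$. The numbers of positive and negative feet then differ by an even integer,
and we make them equal by adding push-offs of $T_+$ or of $T_-$. Choose all the
push-offs in different leaves, and match the negative and positive feet in order
of level. In the graph of this diagram every vertex has valence at least $2$, and
two have valence $3$. So some component has negative Euler characteristic, that
is, $b_1\ge2$. Now apply Theorem~\ref{shear}.
\end{proof}

\subsection{Flexibility or rigidity}

We now drop the standing assumptions on $\F$, and put the cases together.

\begin{thm}\label{main}
Let $\F$ be a smooth co-oriented foliation of a closed, connected, oriented
$3$--manifold $M$, with no sphere or torus leaves. Then at least one of the
following holds.
\begin{enumerate}
\item For every foliated cobordism class, $\F$ is a $C^0$ limit of smooth taut
foliations in that class. In particular, for every $\tau\in\R$ it is a $C^0$
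limit of smooth taut foliations with $\gv=\tau$.
\item $\F$ is an algebraic Anosov foliation.
\item $M$ is a torus bundle over the circle and $\F$ has no holonomy.
\end{enumerate}
\end{thm}
\begin{proof}
Since $\F$ is taut, (1) says exactly that $\F$ is flexible. If there is a compact
leaf, Lemma~\ref{compact} applies. Otherwise a minimal set $K$ is either
exceptional or equal to $M$.

Suppose $K$ is exceptional. By Sacksteder's theorem, $K$ contains a leafwise loop
with nontrivial linear holonomy (see \cite[\S1.2]{ET}). By Duminy's theorem
\cite{Du}, the semiproper leaves of $K$ have a Cantor set of ends. So
Lemma~\ref{noncyclic} applies.

Suppose $K=M$ and $\F$ has no holonomy. Then $\F$ is a $C^0$ limit of fibrations
over the circle, by theorems of Sacksteder and Tischler (see \cite[\S1.2]{ET}).
The fibers are not spheres, since $\pi_2(M)=0$ by Novikov's theorem. Unless (3)
holds they have genus at least $2$, and then $\F$ is a limit of flexible
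foliations by Lemma~\ref{compact}.

Finally, suppose $K=M$ and $\F$ has holonomy. By a theorem of Ghys, some loop has
nontrivial linear holonomy (again see \cite[\S1.2]{ET}). If some leaf has
non-cyclic fundamental group we use Lemma~\ref{noncyclic}. If not, every leaf is
a plane or an annulus, and Lemma~\ref{anosov} or Lemma~\ref{two} applies.
\end{proof}

The theorem of Ghys recalled in the first section shows that alternative (2)
cannot be omitted.

\subsection{Hyperbolic manifolds}

A taut foliation of a closed hyperbolic $3$--manifold has no sphere or torus
leaves. Such a manifold is neither a torus bundle nor Seifert fibered, so
alternatives (2) and (3) do not occur. This gives:

\begin{thm}\label{hyperbolic}
Let $M$ be a closed oriented hyperbolic $3$--manifold with a smooth co-oriented
taut foliation $\F$. Then every foliated cobordism class, and so every real value
of $\gv$, is realized by a smooth taut foliation of $M$ whose plane field is
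homotopic to that of $\F$.
\end{thm}

Thus the Godbillon--Vey invariant is unbounded on every closed hyperbolic
manifold that has a smooth co-oriented taut foliation at all.

\begin{rmk}
Here is an infinite family of rational homology spheres to which
Theorem~\ref{hyperbolic} applies. We obtain it by branching over a closed
transversal, as in \cite{Ca99}. The unit tangent bundle of the $(2,3,7)$ orbifold
is an integral homology sphere, and it carries an algebraic Anosov foliation. Its
geodesic flow has a closed orbit whose complement is the figure-eight knot
complement \cite{De}. Suitably oriented, this orbit is a contracting loop, so it
is isotopic to the closed transversal $\{r=0,\ z=\frac12\}$ in its neighborhood
$N$.

For a prime $p$, the $p$--fold cyclic cover branched over this transversal is a
rational homology sphere, and the foliation pulls back to a smooth taut
foliation. For large $p$ the cover is hyperbolic, by Thurston's Dehn surgery
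theorem. No co-oriented taut foliation of one of these manifolds has a compact
leaf, yet their Godbillon--Vey invariants fill the whole real line.
\end{rmk}

\end{document}
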